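\documentclass[final,1p,times,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hp}[theorem]{Hypotheses}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}

\begin{document}

\begin{frontmatter}

\title{Blow-up for the Purely Quadratic Mean Field Game with Anisotropic Noise in a Bounded Domain with Absorption}
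\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Mean Field Games system with Hamiltonian $\frac12|p|^2$, monotone local coupling $m^\alpha$ and a constant diffusion matrix. For isotropic noise, the Hopf--Cole transformation is known to give smooth solutions for all exponents and dimensions. We show that isotropy cannot be dropped. In every dimension $d\ge10$ there is a diagonal diffusion matrix for which, if $\alpha$ is large, some smooth compactly supported data admit no classical solution. In high dimension an arbitrarily small anisotropy is enough. The results hold with absorbing or periodic boundary conditions.
\end{abstract}

\end{frontmatter}

\section{Introduction}

The Mean Field Games (MFG) system of Lasry and Lions \cite{LL} and of Huang, Malham\'e and Caines \cite{HMC} describes the equilibria of a game with a continuum of small players. In its basic form, a player controls the state
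\[
dX_t=v_t\,dt+\sqrt2\,a^{1/2}dB_t
\]
at the running cost $\frac12|v_t|^2+F(X_t,m(t))$, where $m(t)$ is the distribution of the population. If the players leave the game when they reach the boundary of a domain $\Omega\subset\R^d$, the value function $u$ and the density $m$ solve
\begin{equation}\label{mfg}
\begin{cases}
-u_t-\tr(aD^2u)+\frac12|Du|^2=F(x,m(t)),\\
m_t-\tr(aD^2m)-\dive(mDu)=0,\\
m(0)=m_0,\qquad u(T)=G,\qquad u_{|\partial\Omega}=m_{|\partial\Omega}=0 .
\end{cases}
\end{equation}
Throughout the paper, $a$ is a constant positive definite matrix.

For couplings $F$ which are monotone and regularizing, the solutions of \eqref{mfg} are smooth, and they are the characteristics of a classical solution of the Master Equation. This was proved on the torus by Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL}, with reflection by Ricciardi \cite{Ric}, and with absorption by Di Persio, Garbelli and Ricciardi \cite{DGR}. The last two papers allow a general uniformly elliptic diffusion, and the particular form of $a$ plays no role in them.

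Models of congestion call instead for a \emph{local} coupling, the standard one being
\begin{equation}\label{local}
F(x,m)=m(x)^\alpha,\qquad\alpha>0 .
\end{equation}
Any extension of the classical theory to this case starts from the smoothness of the characteristics. See \cite{Card} for its role in the convergence problem. The results on this question can be grouped as follows.
\begin{itemize}
\item[(i)] \emph{Weak solutions.} They exist and are unique without restrictions on $\alpha$, by the works of Porretta \cite{Por} and of Cardaliaguet, Graber, Porretta and Tonon \cite{CGPT}.
\item[(ii)] \emph{Small exponents.} Classical solutions were obtained by Gomes, Pimentel and S\'anchez-Morgado \cite{GPS1,GPS2} and by Cirant and Goffi \cite{CG}. For Hamiltonians of quadratic growth on the torus, \cite{CG} covers $\alpha<2/(d-2)$, and every $\alpha$ if $d\le2$.
\item[(iii)] \emph{The Hopf--Cole case.} If $a=I$, the functions $e^{-u/2}$ and $me^{u/2}$ solve two heat equations with a potential of the good sign. In this way Cardaliaguet, Lasry, Lions and Porretta \cite[Theorem 4.1]{CLLP} obtained smooth solutions on the torus for all $\alpha$ and all $d$.
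\end{itemize}
In view of (iii), it was conjectured in \cite{CG} that the restriction in (ii) is unnecessary. The same expectation is stated for stationary problems in \cite{Goffi}.

\bigskip
The aim of this paper is to show that smoothness fails for the model \eqref{mfg}--\eqref{local} itself, which differs from the Hopf--Cole case only by the constant matrix $a$. We take
\[
a=\begin{pmatrix}I_k&0\\0&\Lambda I_l\end{pmatrix},\qquad k+l=d,\qquad\Lambda>1,
\]
and we treat two regimes. In the first one, $k,l\ge5$ are arbitrary and $\Lambda$ is large, so that \emph{every dimension $d\ge10$} is covered. In the second one, \emph{$\Lambda>1$ is arbitrary} and $d$ is large. In both regimes, for all large $\alpha$, we construct an unbounded stationary solution of finite energy. We then find data $m_0,G\in\mathcal C_c^\infty(\Omega)$ for which \eqref{mfg} has no classical solution. Thus $\Lambda=1$ is the only ratio for which a statement like (iii) can hold. It also follows that, along suitable characteristics issued from a smooth density, the solutions of the Master Equation of \cite{DGR} have unbounded gradient in the local limit.

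The system has constant coefficients, no potential and no forcing term, and it is polynomial when $\alpha$ is an integer. This rigidity is the main difficulty. Counterexamples to regularity are usually obtained by choosing a singular function and fitting a nonlinearity to it, as in \cite{SY,MS}. Here there is nothing to fit, and the equations have to be solved. For defocusing Schr\"odinger equations, the same difference separates the blow-up results \cite{Tao} and \cite{MRRS}.

The mechanism is the following. Rescale the space so that the noise becomes isotropic; it is then cheaper to move in the first $k$ directions. Suppose that the congestion cost is concentrated in a cone around $\R^k\times\{0\}$. The cone narrows towards its vertex, so a player can leave it cheaply by moving towards the origin along $\R^k$. Escaping from the crowd therefore produces an inward flux, which can sustain an unbounded density at the vertex. We make this rigorous by a shooting argument, whose key point is an invariant quadrant for two combinations of the unknowns (Lemma \ref{quadrant}).

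To pass from the stationary singularity to smooth data, we use monotonicity to linearize the rescaling map at the singular solution. This step follows the blow-up method of partial regularity theory, see \cite{Evans}. The linearization is compact, so it has finitely many unstable directions, and we remove them with Brouwer's theorem. Topological selections of this kind are classical for parabolic blow-up \cite{BK,MZ}. No information on the spectrum is needed.

Section \ref{sec2} contains the notation and the statements. In Section \ref{sec3} we prove the nonexistence theorem, taking for granted the stationary solution and two propositions on its perturbations. The stationary solution is constructed in Section \ref{sec4}, and the two propositions are proved in Section \ref{sec5}.

\section{Notation and assumptions}\label{sec2}

\subsection{Classical solutions}

The set $\Omega$ is either a smooth, bounded, connected open subset of $\R^d$, or a flat torus. In the second case the boundary conditions are omitted. We assume that $0\in\Omega$. We write $B_r$ for the ball of radius $r$ centered at $0$, and $Q_r=(-r^2,r^2)\times B_r$. The notation $X\simeq Y$ means that $cY\le X\le CY$ for positive constants $c,C$.

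\begin{definition}
The data $(m_0,G)$ are admissible if $m_0,G\in\mathcal C_c^\infty(\Omega)$ and $m_0$ is a probability density. A classical solution is a pair $u,m\in\mathcal C^{1,2}([0,T]\times\overline\Omega)$, with $m\ge0$, which satisfies the system pointwise.
\end{definition}

Admissible data satisfy the compatibility conditions needed for Schauder estimates in $\mathcal C^{1+\frac\gamma2,2+\gamma}$ up to the boundary. Hence the corners of the cylinder are no obstruction to classical solvability; see the proof of Corollary \ref{cor}.

\subsection{Assumptions and main results}

\begin{hp}\label{hyp}
We have $a=\operatorname{diag}(I_k,\Lambda I_l)$ with $k+l=d$, and one of the following holds:
\begin{itemize}
\item[(I)] $k\ge5$, $l\ge5$ and $\Lambda\ge\Lambda_0(k,l)$;
\item[(II)] $\Lambda>1$, $d\ge d_0(\Lambda)$ and $k=\lfloor d/2\rfloor$.
\end{itemize}
Moreover, $\alpha\ge\alpha_0(k,l,\Lambda)$.
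\end{hp}

The finite thresholds $\Lambda_0>1$, $d_0\ge10$ and $\alpha_0>d$ are fixed in Section \ref{sec4}. We set $\beta=2/\alpha$.

\begin{theorem}\label{thm:stat}
Let Hypotheses \ref{hyp} hold. Then there exist $c_*>0$ and smooth functions $\phi_1$ and $\phi_2>0$ on the unit sphere such that
\begin{equation}\label{profile}
\bar u(x)=-c_*\log|x|+\phi_1(x/|x|),\qquad \bar m(x)=|x|^{-\beta}\phi_2(x/|x|)
\end{equation}
solve
\[
-\tr(aD^2\bar u)+\tfrac12|D\bar u|^2=\bar m^\alpha,\qquad \tr(aD^2\bar m)+\dive(\bar mD\bar u)=0,
\]
pointwise in $\R^d\setminus\{0\}$ and in the sense of distributions in $\R^d$.
\end{theorem}

Note that the energy density $\bar m|D\bar u|^2+\bar m^{\alpha+1}$ is locally integrable.

\begin{theorem}\label{thm:main}
Let Hypotheses \ref{hyp} hold. For every $\Omega$ there exists $T_0>0$ such that, for each $T\in(0,T_0)$, there are admissible data $(m_0,G)$ for which \eqref{mfg}--\eqref{local} has no classical solution.
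\end{theorem}

Let $S_\eps$ be the semigroup generated by $\tr(aD^2)$ in $\Omega$, with Dirichlet conditions, and set $F_\eps(\cdot,m)=S_\eps\big((S_\eps m)^\alpha\big)$. These couplings are monotone and regularizing, and $\frac{\delta F_\eps}{\delta m}(x,m,y)=0$ for $y\in\partial\Omega$. By \cite{DGR}, the system \eqref{mfg} with coupling $F_\eps$ has a unique solution $(u_\eps,m_\eps)$. Moreover $u_\eps(t,x)=U_\eps(t,x,m_\eps(t))$, where $U_\eps$ is the classical solution of the Master Equation with absorption.

\begin{corollary}\label{cor}
Let $\Omega$ be a bounded domain, and let $T,m_0,G$ be as in Theorem \ref{thm:main}. Then, as $\eps\to0$,
\[
\sup_{t,x}m_\eps(t,x)\to+\infty,\qquad\sup_{t,x}|D_xU_\eps(t,x,m_\eps(t))|\to+\infty .
\]
\end{corollary}

\begin{remark}
The data depend on $T$, so there is no conflict with short time existence for given data. We do not claim that the dimension $10$ is optimal. The results say nothing about moderate values of $\alpha$, or about the Hamiltonians $|p|^\gamma$ with isotropic noise.
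\end{remark}

\subsection{Normalization and the monotonicity identity}

Let $b=1/(\Lambda-1)$. We replace $x$ by $a^{-1/2}x$, divide $u$ by $1+b$, and divide $m$ by $(1+b)^{1/\alpha}$. The equations become
\begin{equation}\label{S}
-u_t-\Delta u+H(Du)=f(m),\qquad m_t-\Delta m-\dive(mADu)=0,
\end{equation}
where
\[
A=\operatorname{diag}\big((1+b)I_k,\,bI_l\big),\qquad H(p)=\tfrac12Ap\cdot p,\qquad f(m)=|m|^{\alpha-1}m .
\]
This change preserves the form \eqref{profile} and the class of domains. The mass of an admissible $m_0$ becomes a fixed number $\mathfrak m>0$. From now on we only work with \eqref{S}, which on the torus is a particular case of the systems studied in \cite{CG}.

Suppose that $(u,m)$ solves \eqref{S}, and that $(u',m')$ solves \eqref{S} with error terms $r_1$, $r_2$ added to the two right-hand sides. Set
\[
\varphi=u-u',\qquad\nu=m-m',\qquad J=\nu ADu'+mAD\varphi,
\]
\[
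e=\nu\big(f(m)-f(m')\big)+(m+m')H(D\varphi).
\]
Subtracting the equations, we find the local form of the Lasry--Lions identity \cite{LL}:
\begin{equation}\label{LL}
e+(\nu\varphi)_t=\dive\big(\varphi D\nu-\nu D\varphi+\varphi J\big)+\nu r_1-\varphi r_2 .
\end{equation}

\section{Nonexistence of classical solutions}\label{sec3}

Let $(\bar u,\bar m)$ be the stationary solution of \eqref{S} given by Theorem \ref{thm:stat}, and let $\bar v=AD\bar u$. Then
\begin{equation}\label{weights}
\bar m\simeq|x|^{-\beta},\qquad f'(\bar m)\simeq|x|^{\beta-2},\qquad|\bar v|\le C|x|^{-1}.
\end{equation}
Both the system \eqref{S} and the pair $(\bar u,\bar m)$ are invariant under the scaling
\[
u_\lambda(t,x)=u(\lambda^2t,\lambda x)+c_*\log\lambda,\qquad m_\lambda(t,x)=\lambda^\beta m(\lambda^2t,\lambda x).
\]
Given a pair $(u,m)$ on $Q_1$ with $m\ge0$, we write $w=u-\bar u$, $\mu=m-\bar m$, and
\[
X(u,m)=(Dw,\mu),\qquad E(u,m)^2=\int_{Q_1}\mu\big(f(m)-f(\bar m)\big)+(m+\bar m)H(Dw).
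\]
We will use the elementary relations
\begin{equation}\label{elem}
\mu\big(f(m)-f(\bar m)\big)\simeq(m+\bar m)^{\alpha-1}\mu^2\simeq f'(\bar m)\mu^2+|\mu|^{\alpha+1}.
\end{equation}

Let $\cH$ be the Hilbert space of the pairs $(p,\mu):Q_1\to\R^d\times\R$ with norm
\[
\norm{(p,\mu)}^2=\int_{Q_1}\bar m\,Ap\cdot p+f'(\bar m)\mu^2 .
\]
Then $\norm{X(u,m)}\le CE(u,m)$. Moreover $X(u_{1/2},m_{1/2})=\cR X(u,m)$, where $\cR$ is the bounded operator
\[
\cR(p,\mu)(t,x)=\big(2^{-1}p,\,2^{-\beta}\mu\big)(t/4,x/2).
\]
The \emph{linearized system} is $\cL_1(w,\mu)=\cL_2(w,\mu)=0$, where
\begin{equation}\label{lin}
\begin{aligned}
\cL_1(w,\mu)&=-w_t-\Delta w+\bar v\cdot Dw-f'(\bar m)\mu,\\
\cL_2(w,\mu)&=\mu_t-\Delta\mu-\dive(\mu\bar v+\bar mADw).
\end{aligned}
\end{equation}
We call $\cS$ the space of the pairs $(Dw,\mu)\in\cH$ such that $(w,\mu)$ solves it in $Q_1$ in the sense of distributions. Clearly $\cR\cS\subset\cS$.

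\begin{proposition}\label{prop:lin}
The space $\cS$ is closed. If $\Pi$ is the orthogonal projection onto $\cS$, then $\cK=\cR\Pi$ is compact. For each $\eps>0$ there exists $\delta>0$ with the following property. If $(u,m)$ is a $\mathcal C^{1,2}$ solution of \eqref{S} in $Q_1$, with $m\ge0$ and $E(u,m)\le\delta$, then $X=X(u,m)$ satisfies
\[
\norm{\cR X-\cK X}\le\eps E(u,m),\qquad E(u_{1/2},m_{1/2})\le\norm{\cR X}+\eps E(u,m).
\]
\end{proposition}

We fix $\rho\in(\frac12,1)$ such that $\cK$ has no eigenvalue of modulus $\rho$. Let $P_+$ and $P_-$ be the spectral projections associated with $\{|z|>\rho\}$ and $\{|z|<\rho\}$. The range $\cH_+$ of $P_+$ is a finite dimensional subspace of $\cS$, on which $\cK=\cR$ is invertible. Setting $\cT=\cK/\rho$, we have
\begin{equation}\label{dich}
\sum_{j\ge0}\big(\norm{\cT^jP_-}+\norm{\cT^{-j}P_+}\big)<\infty .
\end{equation}
Let $\mathcal B$ be the closed unit ball of $\cH_+$. It is convenient to shift the time interval to $[-\lambda^2,\lambda^2]$, so that $T=2\lambda^2$.

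\begin{proposition}\label{prop:data}
There exists $C>0$ with the following property. Let $\eps\in(0,1)$, let $\delta>0$ be small in terms of $\eps$, and let $\lambda>0$ be small in terms of $\eps$, $\delta$ and $\Omega$. Then there is a family of admissible data $(m_0^\theta,G^\theta)$, $\theta\in\mathcal B$, such that, if each of them has a classical solution $(u^\theta,m^\theta)$ on $[-\lambda^2,\lambda^2]$, then
\[
\norm{X(u^\theta_\lambda,m^\theta_\lambda)-\delta\theta}\le C\eps\delta,\qquad E(u^\theta_\lambda,m^\theta_\lambda)\le C\delta(\norm\theta+\eps),
\]
and the map $\theta\mapsto X(u^\theta_\lambda,m^\theta_\lambda)\in\cH$ is weakly continuous.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eps>0$ be small; the constants $C$ below do not depend on it. We take $\delta$ so small that Proposition \ref{prop:data} applies, and that Proposition \ref{prop:lin} holds with $\eps\rho/(1+\norm{P_+})$ in place of $\eps$. Then we take any sufficiently small $\lambda$. Suppose by contradiction that all the data $(m_0^\theta,G^\theta)$ have a classical solution.

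For $j\ge0$ and $\lambda_j=2^{-j}\lambda$, define the following functions of $\theta$:
\[
Y_j=\frac{X(u^\theta_{\lambda_j},m^\theta_{\lambda_j})}{\delta\rho^j},\qquad E_j=\frac{E(u^\theta_{\lambda_j},m^\theta_{\lambda_j})}{\delta\rho^j},\qquad h_j=Y_{j+1}-\cT Y_j .
\]
Let $\hat h_j$ be the point of $\eps\mathcal B$ nearest to $P_+h_j$. Since $Y_j=\rho^{-j}\cR^jY_0$ is weakly continuous and $P_+$ has finite rank, the map
\[
\theta\longmapsto\theta-P_+Y_0-\sum_{j\ge0}\cT^{-j-1}\hat h_j
\]
is continuous on $\mathcal B$. Its values have norm at most $C\eps$, by Proposition \ref{prop:data} and \eqref{dich}. If $C\eps\le1$, Brouwer's theorem gives a fixed point $\theta$. For this $\theta$ we have
\begin{equation}\label{fix}
P_+Y_0=-\sum_{j\ge0}\cT^{-j-1}\hat h_j,\qquad\norm\theta+\norm{Y_0}+E_0\le C\eps .
\end{equation}

We claim that $E_j\le1$ for all $j$. Assume this for $j\le i$. Proposition \ref{prop:lin} gives $\norm{h_j}\le\eps/(1+\norm{P_+})$, hence $\hat h_j=P_+h_j$, for $j\le i$. By \eqref{fix},
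\[
P_+Y_{i+1}=-\sum_{j>i}\cT^{i-j}\hat h_j,\qquad P_-Y_{i+1}=\cT^{i+1}P_-Y_0+\sum_{j\le i}\cT^{i-j}P_-h_j .
\]
Thus $\norm{Y_{i+1}}\le C\eps$, with $C$ independent of $i$. Using Proposition \ref{prop:lin} again, we get $E_{i+1}\le\norm{Y_{i+1}}+\eps\le1$ if $\eps$ is small. This proves the claim.

It follows that $m^\theta_{\lambda_j}\to\bar m$ in $L^2(Q_1)$. But $m^\theta$ is bounded, so $m^\theta_{\lambda_j}\to0$ uniformly. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that one of the two quantities is bounded along a sequence $\eps\to0$. If $m_\eps$ is bounded, so is $F_\eps(\cdot,m_\eps)$. Then $u_\eps$ and $Du_\eps$ are bounded, by the maximum principle and the gradient estimate for equations with natural growth \cite[Chapter V]{LSU}. Hence $Du_\eps$ is bounded in both cases.

The Fokker--Planck equation has then a bounded drift, so $m_\eps$ is bounded in a H\"older space \cite[Chapter III]{LSU}. In turn, $u_\eps$ is bounded in $W^{2,1}_q$ for every finite $q$ \cite[Theorem IV.9.1]{LSU}. A subsequence converges to a solution of the local problem, with $m$ and $Du$ H\"older continuous. By the Schauder estimates \cite[Theorem IV.5.2]{LSU}, applied first to $u$ and then to $m$, this solution is classical. This contradicts Theorem \ref{thm:main}.
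\end{proof}

\section{The stationary MFG system}\label{sec4}

In this section we prove Theorem \ref{thm:stat}.

\subsection{Reduction to ordinary differential equations}

For $x=(x',x'')\in\R^k\times\R^l$, we set $R=|x|^2$ and $\eta=|x''|^2/R\in[0,1]$. Let $n=d/2$, and let $\omega$ be the probability density on $(0,1)$ proportional to $\eta^{l/2-1}(1-\eta)^{k/2-1}$. We define
\[
\sigma=\eta(1-\eta)\omega,\qquad I(\eta)=\int_0^\eta\omega,\qquad LV=\frac{(\sigma V')'}{\omega}=\eta(1-\eta)V''+\Big(\frac l2-n\eta\Big)V'.
\]
Since $\sigma'=(l/2-n\eta)\omega$, the function $\sigma$ is concave with respect to the variable $I$, and it vanishes for $I=0$ and $I=1$. Its maximum is at least $\int_0^1\sigma\,d\eta=\frac{kl}{d(d+2)}$. Therefore
\begin{equation}\label{stein}
\min(I,1-I)\le\frac{d(d+2)}{kl}\,\sigma .
\end{equation}

We look for a solution of the form
\[
\bar u=\frac{\mathsf u}\alpha,\qquad\bar m^\alpha=\frac4\alpha\,e^{\mathsf w},\qquad\mathsf u=-\kappa\log R+V(\eta),\qquad\mathsf w=-\log R+W(\eta),
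\]
with $\kappa>0$. The stationary version of \eqref{S} reads
\[
-\frac R4\Delta\mathsf u+N_1=e^W,\qquad\frac R4\big(\Delta\mathsf w+b\Delta\mathsf u+\Delta_{x'}\mathsf u\big)+N_2=0,
\]
where
\[
N_1=\frac R{4\alpha}H(D\mathsf u),\qquad N_2=\frac R{4\alpha}D\mathsf w\cdot(D\mathsf w+AD\mathsf u).
\]
We have $D\mathsf u=-\frac2R\big((\kappa+\eta V')x',(\kappa-(1-\eta)V')x''\big)$, and similarly for $D\mathsf w$. Hence $\alpha N_1$ and $\alpha N_2$ are polynomials in $(\eta,\kappa,V',W')$, independent of $\alpha$. Each of their monomials which contains $V'$ or $W'$ has a factor $\eta$.

Set $g=e^W$ and $\bar g=(n-1)\kappa$. A direct computation gives
\[
\frac R4\Delta\mathsf u=LV-\bar g,\qquad\frac R4\Delta_{x'}\mathsf u=\eta LV-(n-2)\eta(1-\eta)V'-\kappa\Big(\frac k2-1+\eta\Big).
\]
So we have to solve, in $(0,1)$,
\begin{align}
LV&=\bar g-g+N_1,\label{ode1}\\
LW&=n-1+\kappa\Big(\frac k2-1+\eta\Big)+b\bar g-(\eta+b)LV+(n-2)\eta(1-\eta)V'-N_2,\label{ode2}
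\end{align}
with $V'$ and $W'$ bounded.

Suppose that $\sigma V'$ and $\sigma W'$ vanish at $\eta=0$. Then they both vanish at $\eta=1$ if
\begin{equation}\label{match}
\int_0^1(g-N_1)\,\omega=\bar g,\qquad\int_0^1(\eta_*-\eta)(g-N_1)\,\omega=1,\qquad\text{where }\eta_*=\frac{l/2-1-b}{n-1}.
\end{equation}
Indeed, the first condition says that $\int\omega LV=0$. For the second one, we integrate \eqref{ode2} against $\omega$, using $\int\eta\omega=l/d$ and $\int\sigma V'=\int(1-\eta)\omega LV$. We obtain
\begin{align*}
\int_0^1\omega LW&=n-1+\Big(\frac kd+b\Big)\bar g+(n-1)\int_0^1(\eta_*-\eta)\,\omega LV\\
&=(n-1)\Big(1-\int_0^1(\eta_*-\eta)(g-N_1)\,\omega\Big),
\end{align*}
because $(n-1)(\eta_*-l/d)=-b-k/d$.

\subsection{Choice of the parameters}

We will compare $\sigma W'$ with $\omega\chi$, where
\begin{equation}\label{chi}
\chi=\eta(1-\eta)\Big(\frac{n-3}{\eta+b}-\frac{\omega'}\omega\Big)=\frac{\eta^2+\big(\frac k2-2+(n-2)b\big)\eta-\big(\frac l2-1\big)b}{\eta+b}.
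\end{equation}
Note that $\chi(0)<0$ and $\chi'=1+(n-3)b(1+b)(\eta+b)^{-2}>0$.

The two cases of Hypotheses \ref{hyp} correspond to two limits:
\begin{itemize}
\item[(I)] $k,l\ge5$ are fixed and $b\to0$;
\item[(II)] $b>0$ is fixed, $k=\lfloor d/2\rfloor$ and $d\to\infty$.
\end{itemize}
In the rest of this section, unless otherwise stated, all assertions are meant to hold sufficiently far along the limit under consideration. The constants are uniform along it and independent of $\alpha$. This defines $\Lambda_0$ and $d_0$.

\begin{lemma}\label{param}
One can choose $\eta_0\in(0,\frac12)$ so that, setting
\[
\eta_j=\eta_0e^{-j/n}\quad(1\le j\le4),\qquad\tau=\eta_0/n,\qquad I_0=I(\eta_0),
\]
the following properties hold.
\begin{itemize}
\item[(a)] $\eta_0+\gamma\le\eta_*<1$ for a constant $\gamma\in(0,1)$, and $\eta\omega'/\omega\simeq n$ in $(0,\eta_0]$.
\item[(b)] $\chi\simeq n$ and $\eta+b\simeq\eta_0$ in $[\eta_4,\eta_0]$.
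\item[(c)] For each constant $C$, we have $(\omega\chi)'>(n+C)\omega$ at the points of $(0,\eta_0]$ where $\chi\ge0$.
\item[(d)] $\displaystyle\sup_{s\le\eta_4}I(s)\Big(\frac{\eta_4+b}{s+b}\Big)^{n-2}\to\infty$.
\item[(e)] $\tau\to0$, $I_0\to0$, and $n+|\log I_0|=o(\tau^2/I_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\eta\omega'/\omega=\big(l/2-1-(n-2)\eta\big)/(1-\eta)$.

\emph{Case (I).} Take $\eta_0=b^{1/d}$. Then (a) holds, with $\eta\omega'/\omega\ge1$. In $[\eta_4,\eta_0]$ we have $\chi\to k/2-2>0$, which gives (b). Where $\chi\ge0$,
\[
\frac{(\omega\chi)'}\omega\ge\chi'+\frac\chi{\eta+b}=\frac{((\eta+b)\chi)'}{\eta+b}\ge\frac{k/2-2}{\eta_0+b}\to\infty,
\]
which gives (c). For $s=b$, the quantity in (d) is at least $c\,b^{2-k/2+(n-2)/d}\ge c\,b^{-2/d}$, since $k\ge5$. Finally $I_0\simeq\eta_0^{l/2}$, and (e) follows from $l\ge5$.

\emph{Case (II).} By Laplace's method, $\frac1n\log I(s)\to\frac12\log(4s(1-s))$ for $s\in(0,\frac12)$. The function
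\[
\Theta(s)=\tfrac12\log(4s(1-s))-\log(s+b)
\]
has its strict maximum at $s_b=b/(1+2b)<\frac12$. Hence $\Theta(s_b)>\Theta(\frac12)=-\log(\frac12+b)$, and we can fix $\eta_0\in(s_b,\frac12)$ such that $\Theta(s_b)+\log(\eta_0+b)>0$. This gives (d). Property (a) holds because $\eta_*\to\frac12$, and (e) holds because $I_0$ is exponentially small.

Next, $\chi/n$ converges in $\mathcal C^1([0,1])$ to the increasing function $b+\frac12-\frac{b(1+b)}{\eta+b}$. This function vanishes at $s_b$, whence (b). Its derivative at $s_b$ is $\frac{(b+1/2)^2}{b(1+b)}>1$, so $\chi'>n+C$ in a fixed neighbourhood of $s_b$. To the left of this neighbourhood $\chi<0$, and to its right $\chi\omega'/\omega\ge cn^2$ up to $\eta_0$. This gives (c).
\end{proof}

By (a) we have $(\eta\omega)'\simeq n\omega$ in $(0,\eta_0]$. Consequently
\begin{equation}\label{sizes}
\sigma\simeq\eta\omega\simeq nI\ \text{ in }(0,\eta_0],\qquad\omega\simeq I_0/\tau\ \text{ in }[\eta_4,\eta_0],\qquad\eta_j-\eta_{j+1}\simeq\tau .
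\end{equation}

\subsection{A truncated shooting problem}

Let $M_*=2/\gamma$ and $M(\eta)=\int_0^\eta g\omega$. We modify \eqref{ode1}--\eqref{ode2} in two ways. First, we replace $N_1$ and $N_2$ by their projections onto the interval $\{|s|\le\frac1{8(1+b)}\}$, keeping the same names. Second, we replace the relation $g=e^W$ by
\[
g=\min\{1,(M_*+1-M)_+\}\,e^W\ \text{ in }[0,\eta_0],\qquad g=\min\{e^W,\tfrac18\}\ \text{ in }(\eta_0,1).
\]
The discussion of \eqref{match} applies without changes to the modified system.

Given $W_0\ge0$ and $\bar g\in[\frac12,M_*]$, we solve the modified system with $W(0)=W_0$ and with $V',W'$ continuous at $0$. Near $\eta=0$, we write
\[
V'=\frac1\sigma\int_0^\eta\omega LV,\qquad W'=\frac1\sigma\int_0^\eta\omega LW,
\]
and we substitute the right-hand sides of the equations. Since $I/\sigma$ is bounded, and $V'$, $W'$ only appear there with a factor $\eta$, the contraction principle gives a unique local solution. It extends to $[0,1)$, because $M$, $N_1$ and $N_2$ are bounded, and hence so are $\sigma V'$ and $\sigma W'$. It depends continuously on $(W_0,\bar g)$.

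The relevant quantities are
\[
Z=(n-2)M-(\eta+b)M',\qquad Y=\omega\chi-\sigma W'.
\]
Inserting \eqref{ode1} into \eqref{ode2}, we get
\begin{equation}\label{Weq}
(\sigma W')'=-Z+r\omega,
\end{equation}
where
\[
r=n-1+\kappa\Big(\frac k2-1+\eta\Big)-\eta\bar g-(\eta+b)N_1-N_2+\frac{n-2}\omega\int_0^\eta(\bar g+N_1)\,\omega .
\]
By \eqref{sizes}, and since $\eta_0=n\tau=o(n)$, we have
\begin{equation}\label{rbound}
0<r\le n+C\qquad\text{in }(0,\eta_0].
\end{equation}
We denote by $s_0\in(0,\eta_4)$ the zero of $\chi$.

\begin{lemma}\label{quadrant}
Assume that $M(\eta_0)\le M_*$. Then there exists $\eta_c\in(s_0,\eta_4)$ such that $W'>0$ in $(0,\eta_c]$, and $Y,Z\ge0$ in $[\eta_c,\eta_0]$. In particular, $e^{W_0}I(s_0)\le M_*$.
\end{lemma}

\begin{proof}
In $(0,\eta_0]$ we have $M'=e^W\omega$. By \eqref{chi} and \eqref{Weq},
\begin{equation}\label{coop}
Z'=\frac{(\eta+b)M'}\sigma\,Y,\qquad Y'=Z+(\omega\chi)'-r\omega .
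\end{equation}
Since $b>0$, we have $Z<0$ near $\eta=0$. Let $\eta_c$ be the first zero of $Z$ in $(0,\eta_0]$, or $\eta_c=\eta_0$ if there is none.

In $(0,\eta_c]$, we have $W'>0$ by \eqref{Weq} and \eqref{rbound}, so that $M\ge e^{W_0}I\ge I$. In the same interval, $M/(\eta+b)^{n-2}$ is increasing. If $\eta_c\ge\eta_4$, Lemma \ref{param}(d) would give $M(\eta_4)>M_*$. Hence $\eta_c<\eta_4$, with $Z(\eta_c)=0$ and $Z'(\eta_c)\ge0$.

It follows that $Y(\eta_c)\ge0$. Thus $\omega\chi\ge\sigma W'>0$ at $\eta_c$, which means that $\eta_c>s_0$. By Lemma \ref{param}(c), we have $(\omega\chi)'-r\omega>0$ in $[\eta_c,\eta_0]$. There, \eqref{coop} is a linear system for $(Z,Y)$ with nonnegative coefficients, source and initial data. So $Y,Z\ge0$.
\end{proof}

\begin{lemma}\label{miranda}
There exist $W_0\ge0$ and $\bar g\in[\frac12,M_*]$ such that \eqref{match} holds and $\frac34\le M(\eta_0)\le M_*$.
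\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $[\frac12,M_*]$. Consider the continuous functions of $(W_0,\bar g)$
\[
\Phi_1=\int_0^1(\eta_*-\eta)(g-N_1)\,\omega-1,\qquad\Phi_2=\bar g-\pi\Big(\int_0^1(g-N_1)\,\omega\Big).
\]
The truncations and Lemma \ref{param}(a) give
\begin{equation}\label{phi}
\gamma M(\eta_0)-\frac54\le\Phi_1\le M(\eta_0)-\frac34,\qquad\Big|\int_0^1(g-N_1)\,\omega-M(\eta_0)\Big|\le\frac14 .
\end{equation}
Clearly $\Phi_2\le0$ for $\bar g=\frac12$, and $\Phi_2\ge0$ for $\bar g=M_*$.

Fix $W_+>0$ with $e^{W_+}I(s_0)>M_*$. For $W_0=W_+$, Lemma \ref{quadrant} shows that $M(\eta_0)>M_*$, so that $\Phi_1>0$.

Now let $W_0=0$. As long as $\eta\le\eta_0$ and $W$ stays below a level $K$, \eqref{Weq} and \eqref{rbound} give $LW\le C(e^K+n)$. By \eqref{sizes}, we deduce that $W\le C_1(e^K\tau+1)$, with $C_1$ independent of $K$. We choose $K=2C_1$. Since $\tau\to0$, this level is not reached in $[0,\eta_0]$. Hence $M(\eta_0)\le e^KI_0\to0$, and $\Phi_1<0$.

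By the Poincar\'e--Miranda theorem, $\Phi_1$ and $\Phi_2$ have a common zero in $[0,W_+]\times[\frac12,M_*]$. At this zero, \eqref{phi} gives $\frac34\le M(\eta_0)\le\frac5{4\gamma}$. So $\int(g-N_1)\omega$ belongs to $[\frac12,M_*]$, and the projection $\pi$ can be dropped.
\end{proof}

\subsection{Removal of the truncations}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
We take the solution given by Lemma \ref{miranda}, to which Lemma \ref{quadrant} applies. We already know that $g=e^W$ in $[0,\eta_0]$.

\emph{Step 1: $Z\ge cn$ in $[\eta_2,\eta_0]$.} Let $\eta\in[\eta_3,\eta_0]$. By Lemma \ref{param}(a), we have $\omega(\eta_4)\le(1-c)\omega(\eta)$. We integrate the second equation of \eqref{coop} from $\eta_4$ to $\eta$. Since $\chi$ is increasing and $\chi\simeq n$, we obtain
\[
Y(\eta)\ge(\omega\chi)(\eta)-(\omega\chi)(\eta_4)-CnI(\eta)\ge(cn-C\eta_0)\,\omega(\eta)\ge c'n\,\omega(\eta).
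\]
The first equation of \eqref{coop} then gives $Z'\ge cnM'$ in $[\eta_3,\eta_0]$. So $Z$ is nondecreasing there, and
\[
Z(\eta_2)\ge cn\big(M(\eta_2)-M(\eta_3)\big).
\]
Integrating the identity $(n-2)M=Z+(\eta+b)M'$ over $[\eta_3,\eta_2]$, we also find
\[
n\tau M(\eta_3)\le C\tau Z(\eta_2)+C\eta_0\big(M(\eta_2)-M(\eta_3)\big)\le C\tau Z(\eta_2).
\]
The last two inequalities give $Z(\eta_2)\ge cnM(\eta_2)$. Moreover $M/(\eta+b)^{n-2}$ is nonincreasing where $Z\ge0$, so $M(\eta_2)\ge cM(\eta_0)\ge\frac34c$. This completes the step.

\emph{Step 2: $W$ is very negative at $\eta_0$.} Since $Y\ge0$, we have $\sigma W'\le CnI_0/\tau$ at $\eta_2$. By \eqref{Weq}, Step 1 and Lemma \ref{param}(e),
\[
\sigma W'\le CnI_0/\tau-cn\tau\le-c'n\tau\qquad\text{in }[\eta_1,\eta_0].
\]
Hence $W'\le-c\tau/I_0$ in this interval. On the other hand, $Z(\eta_1)\ge0$ and \eqref{sizes} give $e^{W(\eta_1)}\le C/I_0$. Therefore
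\begin{equation}\label{drop}
W'(\eta_0)\le0,\qquad W(\eta_0)\le\log(C/I_0)-c\tau^2/I_0 .
\end{equation}

\emph{Step 3: $g=e^W$ in $(\eta_0,1)$.} In this interval $\frac14\le LV\le C$. Since $\sigma V'$ vanishes at $1$, we get $-C(1-I)\le\sigma V'\le0$. Then \eqref{ode2} gives $LW\le Cn$ in $(\eta_0,1)$. By \eqref{stein}, it also gives $|LW|\le Cn$ where $I\ge\frac12$.

Where $I\le\frac12$ we integrate from $\eta_0$, and where $I\ge\frac12$ we integrate from $1$. In both cases we obtain $\sigma W'\le Cn\min(I,1-I)\le Cn\sigma$. Hence $W\le W(\eta_0)+Cn$ in $[\eta_0,1)$. By \eqref{drop} and Lemma \ref{param}(e), the right-hand side tends to $-\infty$. In particular $e^W<\frac18$.

\emph{Step 4: Choice of $\alpha_0$.} We now fix $k$, $l$ and $b$, and let the constants depend on them, but not on $\alpha$. In $[\eta_c,\eta_0]$ the function $g$ is bounded, because $Z\ge0$ and $\eta_c>s_0$. It is increasing in $[0,\eta_c]$, and smaller than $\frac18$ in $(\eta_0,1)$. Hence $|LV|\le C$ in $(0,1)$.

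Since $\sigma V'$ vanishes at both ends, \eqref{stein} gives $|V'|\le C$. Then $|LW|\le C$ by \eqref{ode2}, and $|W'|\le C$ in the same way. The untruncated terms $N_1$, $N_2$ are therefore bounded by $C/\alpha$. We choose $\alpha_0>d$ so that their truncation is inactive for $\alpha\ge\alpha_0$.

\emph{Step 5: Regularity.} The functions $\bar u$ and $\bar m>0$ have the form \eqref{profile}, with $c_*=2\kappa/\alpha$. They are locally Lipschitz in $\R^d\setminus\{0\}$, and they solve the system outside the subspaces $\{x'=0\}$ and $\{x''=0\}$. These have codimension at least $5$, so the equations hold weakly in $\R^d\setminus\{0\}$. Elliptic regularity, applied to the two equations in turn, shows that $\bar u$ and $\bar m$ are smooth there. Finally, the origin is removable, because the fluxes are $O(|x|^{-1-\beta})$, the other terms are $O(|x|^{-2})$, and $d>2+\beta$.
\end{proof}

\section{Linearized system and construction of the data}\label{sec5}

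In this section $A$, $\alpha>d$ and $(\bar u,\bar m)$ are fixed, and the constants may depend on them.

\subsection{Linearization of the rescaling map}

For $\zeta\in\mathcal C_c^\infty(Q_1)$, we define
\[
\mathcal Q_\zeta(w,\mu,J)=\int_{Q_1}\mu w(\zeta_t+\Delta\zeta)+2\mu\,Dw\cdot D\zeta-w\,J\cdot D\zeta .
\]
We also set $s=\frac{2\alpha+2}{\alpha+2}$, whose conjugate exponent is $s'=2+\frac2\alpha$.

\begin{lemma}\label{compact}
Assume that $(\partial_t-\Delta)\mu_j=\dive J_j$ in $Q_1$, and that
\[
\norm{Dw_j}_{L^2}+\norm{(\partial_t+\Delta)w_j}_{L^1}+\norm{\mu_j}_{L^2}+\norm{J_j}_{L^s}\le C .
\]
After adding constants to the $w_j$, a subsequence of $(w_j,\mu_j,J_j)$ has a weak limit $(w,\mu,J)$ in $L^2\times L^2\times L^s$, and $\mathcal Q_\zeta(w_j,\mu_j,J_j)\to\mathcal Q_\zeta(w,\mu,J)$ for all $\zeta$.
\end{lemma}

\begin{proof}
The spatial average of $w_j(t)$ against a fixed bump function has a time derivative which is bounded in $L^1$. By Poincar\'e's inequality, $w_j$ is bounded in $L^2$ up to a constant.

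For any cutoff $\zeta$, the sequence $(\partial_t+\Delta)(\zeta w_j)$ is then bounded in $L^1$. By Duhamel's formula, $\zeta w_j$ is bounded in $L^\infty_tL^1_x$ and relatively compact in $L^1$. By the Gagliardo--Nirenberg inequality, it is bounded in $L^{2+2/d}$. Since $\alpha>d$, it is relatively compact in $L^{s'}$.

Similarly, $\zeta\mu_j$ is a sum of convolutions of the heat kernel and of its gradient with functions bounded in $L^s$. These kernels are locally in $L^q$ for $q<\frac{d+2}{d+1}$, and $\frac1s-\frac12<\frac1{d+2}$. By Young's inequality and the continuity of translations in $L^q$, the sequence $\zeta\mu_j$ is relatively compact in $L^2$. Thus each term of $\mathcal Q_\zeta$ is the product of a strongly and a weakly convergent factor.
\end{proof}

The linearized system is regularizing away from $\{x=0\}$. Indeed, in the scale of local parabolic Sobolev spaces, $(w,\mu)\in H^{j+1}\times H^j$ implies $w\in H^{j+2}$ by the first equation, and $\mu\in H^{j+1}$ by the second one. So the elements of $\cS$ are smooth for $x\ne0$.

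\begin{proof}[Proof of Proposition \ref{prop:lin}]
\emph{Step 1: The linearized system.} Let $(Dw,\mu)\in\cS$ and $J=\mu\bar v+\bar mADw$. By \eqref{weights}, and since $\bar m\in L^{\alpha+1}(Q_1)$, the norms in Lemma \ref{compact} are bounded by $C\norm{(Dw,\mu)}$. It follows that $\cS$ is closed. We claim that
\begin{equation}\label{linid}
\int_{Q_1}\zeta\big(f'(\bar m)\mu^2+\bar mADw\cdot Dw\big)=\mathcal Q_\zeta(w,\mu,J).
\end{equation}
If $\zeta$ vanishes near $\{x=0\}$, we get this by testing the second equation with $\zeta w$ and using the first one. In general, we multiply $\zeta$ by a cutoff at distance $h$ from $\{x=0\}$. By \eqref{weights}, the additional terms are bounded by
\[
C\int_{Q_1\cap\{|x|\le2h\}}f'(\bar m)\mu^2+\bar m|Dw|^2+|x|^{-2-\beta}w^2 .
\]
The integrand belongs to $L^1(Q_1)$ by Hardy's inequality, and \eqref{linid} follows as $h\to0$.

Fix $\zeta\ge0$ with $\zeta=1$ in $Q_{1/2}$. If $X_j\rightharpoonup0$ in $\cS$, then \eqref{linid} and Lemma \ref{compact} give $\norm{\cR X_j}\to0$. Hence $\cK$ is compact.

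\emph{Step 2: Blow-up of solutions.} Let $(u_j,m_j)$ be solutions as in the statement, with $\delta_j=E(u_j,m_j)\to0$. Note that $\delta_j>0$, because $\bar m$ is unbounded. We set
\[
w_j=\frac{u_j-\bar u}{\delta_j},\qquad\mu_j=\frac{m_j-\bar m}{\delta_j},\qquad J_j=\mu_j\bar v+m_jADw_j,\qquad q_j=\frac{f(m_j)-f(\bar m)}{m_j-\bar m},
\]
with $q_j=f'(\bar m)$ where $m_j=\bar m$. Then
\[
\cL_1(w_j,\mu_j)=(q_j-f'(\bar m))\mu_j-\delta_jH(Dw_j),\qquad\cL_2(w_j,\mu_j)=\delta_j\dive(\mu_jADw_j).
\]
The vector field
\[
\Xi_j=\Big(\sqrt{\tfrac12(m_j+\bar m)}\;A^{1/2}Dw_j,\ \sqrt{q_j}\,\mu_j\Big)
\]
has norm $1$ in $L^2(Q_1)$. By \eqref{elem}, $m_j\to\bar m$ in $L^{\alpha+1}$, so $J_j$ is bounded in $L^s$. Moreover,
\[
|(q_j-f'(\bar m))\mu_j|\le C\delta_j(m_j+\bar m)^{\alpha-2}\mu_j^2\le C\delta_jq_j\mu_j^2 .
\]
Hence Lemma \ref{compact} applies. Along a subsequence, $X_j=(Dw_j,\mu_j)$ converges weakly in $\cH$ to some $X=(Dw,\mu)\in\cS$, and the weak limit of $J_j$ is $J=\mu\bar v+\bar mADw$. We may assume that $m_j\to\bar m$ almost everywhere. By Egorov's theorem,
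\[
\Xi_j\rightharpoonup\Xi=\big(\sqrt{\bar m}\,A^{1/2}Dw,\ \sqrt{f'(\bar m)}\,\mu\big)\qquad\text{in }L^2 .
\]

We integrate \eqref{LL}, with $(u',m')=(\bar u,\bar m)$, against $\zeta$. For fixed $j$, a cutoff at distance $h$ from $\{x=0\}$ produces an error $O(h^{d-2-\beta}|\log h|)$. Letting $h\to0$, and then using Lemma \ref{compact} and \eqref{linid}, we find
\[
\int_{Q_1}\zeta|\Xi_j|^2=\mathcal Q_\zeta(w_j,\mu_j,J_j)\longrightarrow\mathcal Q_\zeta(w,\mu,J)=\int_{Q_1}\zeta|\Xi|^2 .
\]
So $\Xi_j\to\Xi$ strongly in $L^2(Q_{1/2})$. The ratios $f'(\bar m)/q_j$ and $2\bar m/(m_j+\bar m)$ are bounded and tend to $1$ almost everywhere. Therefore
\[
\cR X_j\to\cR X\ \text{ in }\cH,\qquad\delta_j^{-1}E\big((u_j)_{1/2},(m_j)_{1/2}\big)\to\norm{\cR X}.
\]
Also $\cK X_j\to\cK X=\cR X$, by compactness. Hence, for a fixed $\eps$, no sequence of solutions with $\delta_j\to0$ can violate one of the two inequalities of the statement.
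\end{proof}

\subsection{Localization of the unstable directions}

We measure the errors in the two equations by
\[
[r,\Psi]^2=\int_{-1}^1\int_{\R^d}\frac{r^2}{f'(\bar m)}+\frac{|\Psi|^2}{\bar m}.
\]

\begin{lemma}\label{localize}
For each $\eps>0$ there are $w^\theta,\mu^\theta\in\mathcal C_c^\infty([-1,1]\times\R^d)$ and compactly supported vector fields $\Psi^\theta$, depending linearly on $\theta\in\cH_+$, such that $\cL_2(w^\theta,\mu^\theta)=\dive\Psi^\theta$ and
\[
\norm{(Dw^\theta,\mu^\theta)-\theta}+[\cL_1(w^\theta,\mu^\theta),\Psi^\theta]\le\eps\qquad\text{for all }\theta\in\mathcal B .
\]
\end{lemma}

\begin{proof}
It is enough to treat each element $\theta$ of a basis. For $i\ge1$, write $\cR^{-i}\theta=(Dw,\mu)\in\cS$, with $w$ of zero mean, and let $z=(w,\mu)$. Since $\rho>\frac12$, we have $\norm{\cR^{-i}\theta}\le C2^i$. So each derivative of $z$ is $O(2^i)$ on the compact subsets of $Q_1\setminus\{x=0\}$.

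We write the linearized system as $z_t=\mathcal Az$, where $\mathcal A$ is a differential operator in $x$. Take $\zeta\in\mathcal C_c^\infty(B_1)$ with $\zeta=1$ in $B_{1/2}$, and define
\[
\tilde z=\zeta z+\sum_{j=1}^d\frac{t^j}{j!}\Big(\mathcal A^j\big(\zeta z(0)\big)-\zeta\,\mathcal A^jz(0)\Big).
\]
The sum is supported in the support of $D\zeta$, and $\partial_t^j\tilde z(0)=\mathcal A^j\tilde z(0)$ for $j\le d$. Hence $\cL_1\tilde z$ and $\cL_2\tilde z$ are supported in $B_1\setminus B_{1/2}$, and they are $O(2^i|t|^d)$ for $|t|\le\frac12$.

Next, we subtract $\psi(x)\int_0^t\int\cL_2\tilde z$ from the second component of $\tilde z$, where $\psi\in\mathcal C_c^\infty(B_1\setminus\overline B_{1/2})$ has integral $1$. The previous properties are preserved, and $\cL_2\tilde z$ now has zero mean at each time. Solving a Neumann problem in $B_1$, we write $\cL_2\tilde z=\dive\Psi$ in $\R^d$, with $\Psi$ supported in $\overline B_1$ and $\norm{\Psi(t)}_{L^2}\le C2^i|t|^d$.

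We rescale by the factor $2^{-i}$, as in the definition of $\cR^i$. We obtain a pair $(w,\mu)$ on $(-2,2)\times\R^d$, compactly supported in $x$, with $(Dw,\mu)=\theta$ in $Q_1$. Its errors, measured as above but on $(-2,2)$, are at most $C2^{i(d-\beta)/2}\,2^i\,4^{-id}$. We fix $i$ so that this number is small.

It remains to mollify in $(t,x)$. By \eqref{weights}, the functions $Dw$, $\mu$, $\bar v\cdot Dw-f'(\bar m)\mu$ and $\mu\bar v+\bar mADw$ are square integrable with the weights $|x|^{-\beta}$, $|x|^{\beta-2}$, $|x|^{2-\beta}$ and $|x|^\beta$ respectively. These are Muckenhoupt $A_2$ weights, so mollifications converge in the corresponding spaces. Hence a fine enough mollification changes the pair and its errors as little as we wish.
\end{proof}

\subsection{Construction of the data}

\begin{proof}[Proof of Proposition \ref{prop:data}]
We build an approximate solution $(u^\sharp,m^\sharp)$, read the data from it, and compare it with the true solution. Besides $\eps$, $\delta$ and $\lambda$, we use a large number $K$ and a small number $h$, chosen in this order. All the estimates are uniform in $\theta\in\mathcal B$.

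\emph{Step 1: Near the origin.} Let $T_K(y)=K+T_0(y-K)$, where $T_0$ is smooth and concave, equal to the identity in $(-\infty,0]$ and constant in $[1,\infty)$. Since $\bar u\to+\infty$ at the origin, $T_K(\bar u)$ is smooth. On $[-1,1]\times\R^d$ we set
\[
u^{\rm in}=T_K(\bar u)+\delta w^\theta,\qquad m^{\rm in}=\bar m+\delta\mu^\theta .
\]
For $\delta$ small, we have $\frac12\bar m\le m^{\rm in}\le2\bar m$ and $\delta|w^\theta|\le\frac12$.

This pair solves \eqref{S} with compactly supported errors $r^{\rm in}$ and $\dive\Psi^{\rm in}$. They consist of three parts. The first is $\delta$ times the errors of Lemma \ref{localize}. The second is made of terms which are quadratic in $\delta$. The third is due to $T_K$; it is $O(|x|^{-2})$ in $r^{\rm in}$ and $O(|x|^{-1-\beta})$ in $\Psi^{\rm in}$, and it is supported in $\{\bar u\ge K\}$. Therefore
\begin{equation}\label{inner}
[r^{\rm in},\Psi^{\rm in}]\le\eps\delta+C_\eps\delta^2+o_K(1)\le2\eps\delta,
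\end{equation}
where $o_K(1)$ tends to $0$ as $K\to\infty$.

\emph{Step 2: Away from the origin.} Fix a ball $B_{4r_0}\Subset\Omega$ on which $\bar u\ge0$ and $\int_{B_{4r_0}}\bar m\le\mathfrak m/2$. Let $0\le\zeta_0\le1$ be equal to $1$ in $B_{2r_0}$, positive exactly in $B_{3r_0}$, and such that all its positive powers are smooth. Let $\psi\ge0$ be smooth, with integral $1$ and compact support in $B_{3r_0}\setminus\overline B_{2r_0}$.

For $\varsigma\in[0,\mathfrak m]$, we prescribe the Cauchy data $(\zeta_0\bar u,\ \zeta_0\bar m+\varsigma\psi)$ at time $-\lambda^2$. For $x\ne0$, the system \eqref{S} determines formally the time derivatives of order at most $d$ at that time. They are smooth, because $\alpha>d$. Let $(u^{\rm out},m^{\rm out})$ be the resulting Taylor polynomial of degree $d$ in $t+\lambda^2$.

This pair equals $(\bar u,\bar m)$ in $B_{2r_0}$ and vanishes outside $B_{3r_0}$. For $|t|\le\lambda^2$, it solves \eqref{S} up to errors bounded by $C\lambda^{2d}$. The maximum principle for the second equation in $B_{4r_0}\setminus B_{r_0}$ also gives $m^{\rm out}\ge-C\lambda^{2d}$.

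We define $(u^\sharp,m^\sharp)$ as $(u^{\rm out},m^{\rm out})$ outside $B_{r_0}$. In $B_{2r_0}$, we define it by $(u^\sharp_\lambda,m^\sharp_\lambda)=(u^{\rm in},m^{\rm in})$. For $\lambda$ small, both definitions give $(\bar u,\bar m)$ in the overlap.

\emph{Step 3: The data.} Let $0\le\xi_h\le1$ be smooth, equal to $0$ in $B_h$ and to $1$ outside $B_{2h}$. We set
\[
G^\theta=u^\sharp(\lambda^2),\qquad m_0^\theta=\xi_h\,m^\sharp(-\lambda^2),
\]
and we choose $\varsigma\in[0,\mathfrak m]$ so that $m_0^\theta$ has mass $\mathfrak m$. These data are admissible and supported in $\overline B_{3r_0}$. They are Lipschitz in $\theta$ for the uniform norm. Moreover $G^\theta\ge-1$, and $G^\theta$ is bounded in $L^1$ independently of all the parameters.

Let $(u,m)$ be a classical solution with these data. By the maximum principle, $u\ge-1$. We test the first equation with $\zeta_1^2$, where $\zeta_1\in\mathcal C_c^\infty(\Omega)$ equals $1$ in $B_{3r_0}$, and we absorb the gradient term into $\zeta_1^2H(Du)$. This gives
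\begin{equation}\label{apriori}
\sup_t\int_{B_{3r_0}}|u(t)|+\iint_{B_{3r_0}}|Du|^2\le C\Big(1+\iint_\Omega f(m)\Big),
\end{equation}
where the time integrals are over $(-\lambda^2,\lambda^2)$.

\emph{Step 4: Comparison.} Let $\varphi=u-u^\sharp$, $\nu=m-m^\sharp$ and
\[
\mathcal D=\iint_\Omega\nu\big(f(m)-f(m^\sharp)\big)+(m+|m^\sharp|)H(D\varphi).
\]
Since $\iint|\nu|^{\alpha+1}\le C\mathcal D$, the right-hand side of \eqref{apriori} is at most $C(1+\mathcal D)$. We integrate \eqref{LL}, with $(u',m')=(u^\sharp,m^\sharp)$, over the whole cylinder. The lateral and terminal contributions vanish, and three others remain.
\begin{itemize}
\item The errors of Step 2 and the negative part of $m^\sharp$ contribute at most $C\lambda^{2d}(1+\mathcal D)$, by \eqref{apriori}.
\item The errors of Step 1 contribute at most $C\eps\delta\,\lambda^{(d-\beta)/2}\mathcal D^{1/2}$. This follows from \eqref{inner}, scaling and the Cauchy--Schwarz inequality, since $m^\sharp\simeq\bar m$ in $B_{r_0}$.
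\item At the initial time, $\nu\le0$ is supported in $\overline B_{2h}$, and $u\ge-1$. So $\int\nu\varphi\le\int_{B_{2h}}m^\sharp(1+|u^\sharp|)$, which is at most $\lambda^{2d}$ for $h$ small.
\end{itemize}
For $\lambda$ small, we conclude that $\lambda^{\beta-d}\mathcal D\le C\eps^2\delta^2+C\lambda^d\le C\eps^2\delta^2$. In the rescaled variables, this implies
\begin{equation}\label{close}
\int_{Q_1}f'(\bar m)|m_\lambda-m^{\rm in}|^2+|m_\lambda-m^{\rm in}|^{\alpha+1}+(m_\lambda+\bar m)|Du_\lambda-Du^{\rm in}|^2\le C\eps^2\delta^2 .
\end{equation}
For $K$ large we have $\norm{X(u^{\rm in},m^{\rm in})-\delta\theta}\le2\eps\delta$. Together with \eqref{close}, this gives the first estimate of the proposition.

For the second estimate, by \eqref{elem} and \eqref{close}, only two more terms have to be bounded. One is $\int_{Q_1}|\delta\mu^\theta|^{\alpha+1}\le C_\eps\delta^{\alpha+1}$. Setting $p=Du^{\rm in}-D\bar u$, the other is
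\[
\int_{Q_1}m_\lambda|p|^2\le\int_{Q_1}\bar m|p|^2+\norm{m_\lambda-\bar m}_{L^2}\norm p_{L^4}^2\le C\delta^2(\norm\theta+\eps)^2+C_\eps\delta^3+o_K(1).
\]
Both are at most $C\delta^2(\norm\theta+\eps)^2$, if $\delta$ is small and $K$ is large.

\emph{Step 5: Continuity.} All the parameters are now fixed. We integrate \eqref{LL} for the two solutions associated with $\theta$ and $\theta'$. Their masses are at most $\mathfrak m$, and \eqref{apriori} holds uniformly. Hence the initial and terminal contributions are $O(\norm{\theta-\theta'})$, and
\[
\iint_\Omega|m^\theta-m^{\theta'}|^{\alpha+1}+m^\theta|Du^\theta-Du^{\theta'}|^2\le C\norm{\theta-\theta'}.
\]
By the strong maximum principle, $m^\theta>0$ inside the cylinder. So $(Du^{\theta'},m^{\theta'})\to(Du^\theta,m^\theta)$ in measure as $\theta'\to\theta$. Since $X(u^{\theta'}_\lambda,m^{\theta'}_\lambda)$ is bounded in $\cH$, it converges weakly to $X(u^\theta_\lambda,m^\theta_\lambda)$.
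\end{proof}

\begin{remark}
On the torus, the density $m_0$ in Theorem \ref{thm:main} can be taken strictly positive. It suffices to add the constant $\lambda^{2d}$ to $m_0^\theta$, and to adjust $\varsigma$. Indeed, \eqref{apriori} holds on the whole torus, with $\zeta_1=1$. So the new initial term in Step 4 is at most $C\lambda^{2d}(1+\mathcal D)$.
\end{remark}

\end{document}
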